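\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\subset}{\subseteq}
\newcommand{\csa}{$C^*$-al\-ge\-bra}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cpt}{\mathbb K}
\newcommand{\Op}{\mathbb O}
\newcommand{\Oinf}{\mathcal O_\infty}
\newcommand{\Lat}{\mathcal L}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fock}{\mathcal F}
\newcommand{\Toe}{\mathcal T}
\newcommand{\ee}{\mathfrak E}
\newcommand{\op}{\mathrm{op}}
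\newcommand{\into}{\hookrightarrow}
\newcommand{\onto}{\twoheadrightarrow}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Sus}{S}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\key}{key}

\title{$C^*$-diagonals for non-simple purely infinite $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Kirchberg, ideal-related $\KK$-theory classifies the separable, nuclear, stable, $\Oinf$-stable \csa s. The simple algebras in this class that satisfy the UCT are known to come from \'etale groupoids. No such description has been available for the non-simple ones, even for those with finitely many ideals.

We prove that a separable, nuclear, stable, $\Oinf$-stable \csa\ has a $C^*$-diagonal if and only if all its ideals satisfy the UCT. There is no restriction on the primitive ideal space, the real rank or the $\K$-theory. Each of these algebras is a Cuntz--Pimsner algebra over a continuous-trace algebra. Unlike in the simple case, the twist on the underlying groupoid cannot be avoided: we find such an algebra with finitely many ideals that is not isomorphic to its opposite.
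\end{abstract}

\maketitle

\section{Introduction}

The classification of simple, purely infinite, nuclear \csa s has two parts. The theorem of E.~Kirchberg and N.~C.~Phillips, together with the UCT of J.~Rosenberg and C.~Schochet \cite{RS}, decides when two such algebras are isomorphic. A supply of models then says what the algebras are. J.~Spielberg \cite{Spielberg} and T.~Katsura \cite{Katsura08} built all Kirchberg algebras in the UCT class from graph-like objects, and hence from \'etale groupoids. X.~Li \cite{Li} went on to find Cartan subalgebras in all classifiable simple \csa s. Recently S.~Evington and P.~Sibbel obtained $C^*$-diagonals, that is, models by principal groupoids, first for stable UCT Kirchberg algebras \cite{ES1} and then for all classifiable simple \csa s \cite{ES2}. The UCT is necessary here, by a theorem of S.~Barlak and X.~Li \cite{BL}.

For non-simple algebras, the first part is provided by Kirchberg's theorem \cite{Kirchberg,Gabe24} that separable, nuclear, stable, $\Oinf$-stable \csa s with primitive ideal space $X$ are classified by $\KK(X)$-theory. Much effort has gone into finding out which algebras this theorem classifies. The purely infinite Cuntz--Krieger algebras are the basic examples, and G.~Restorff showed that their $\K$-theory determines them up to stable isomorphism \cite{Restorff}. The whole class is much larger, even when $X$ is finite. R.~Meyer and R.~Nest \cite{MN12}, and R.~Bentmann and M.~K\"ohler \cite{BK}, found algebras in it that filtrated $\K$-theory cannot tell apart. S.~Arklint, G.~Restorff and E.~Ruiz \cite{ARR12,ARR16} showed that this happens even in real rank zero, and determined the four-point spaces over which it does; see \cite{BM} for finer invariants. These examples arise from cones in a triangulated category, and their construction does not show whether they have a dynamical origin as Cuntz--Krieger algebras do.

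In this paper we supply the second part of the classification in the stable case, for all primitive ideal spaces at once. Below, $\E(X)$-theory is the variant of $\KK(X)$-theory due to M.~Dadarlat and R.~Meyer \cite{DM}.

\begin{theorem}\label{thm1}
Let $A$ be a separable, nuclear, stable, $\Oinf$-stable \csa, and put $X=\Prim(A)$. The following are equivalent.
\begin{itemize}
\item[(1)] Every ideal of $A$ satisfies the UCT.
\item[(2)] $A$ is $\E(X)$-equivalent to a separable continuous-trace \csa\ over $X$.
\item[(3)] $A$ is the Cuntz--Pimsner algebra of a correspondence over a continuous-trace subalgebra $D$, and $I\cap D\into I$ is a $\KK$-equivalence for every ideal $I$ of $A$.
\item[(4)] $A$ has a $C^*$-diagonal. That is, $A\cong C^*_r(\mathcal G,\Sigma)$ for a twist $\Sigma$ over a principal, Hausdorff, \'etale groupoid $\mathcal G$.
\end{itemize}
\end{theorem}

In particular, all the stable algebras studied in \cite{ARR12}, the counterexamples included, have $C^*$-diagonals. So does $A\otimes\mathcal O_2\otimes\Cpt$ for every separable, nuclear $A$. As far as we know, even the existence of a Cartan subalgebra is new, already for algebras with finitely many ideals.

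When $A$ is simple, the algebra in (2) can be taken commutative \cite{RS} and the twist in (4) trivial \cite{ES1}. Neither is possible in general.

\begin{theorem}\label{thm2}
There is a separable, nuclear, stable, $\Oinf$-stable \csa\ $A$ with finitely many ideals, all satisfying the UCT, such that $A\not\cong A^\op$. It is not the \csa\ of an untwisted groupoid, and over $X=\Prim(A)$ it is not $\E(X)$-equivalent to a commutative \csa.
\end{theorem}

The proof of Theorem~\ref{thm1} has three steps. In Section~\ref{sec:ct} we prove that (1) implies (2). The main input is V.~Snaith's theorem \cite{Snaith} that $\K$-theory is obtained from the stable homotopy of $\C P^\infty$ by inverting the Bott element. It allows us to store all ideal-related $\K$-theoretic information in a space and a Dixmier--Douady class. In Section~\ref{sec:local} we map this space into a larger one whose continuous partial self-maps have the open subsets of $X$ as their lattice of invariant open sets. In Section~\ref{sec:pimsner} we turn these maps into a correspondence and prove Theorem~\ref{thm1}. Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:op} proves Theorem~\ref{thm2}.

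The third step builds on earlier ideas. A.~Kumjian \cite{Kumjian04} used Pimsner algebras of infinite multiplicity to make an algebra purely infinite without changing its $\KK$-class. H.~Harnisch and E.~Kirchberg \cite{HK} used them to prescribe the ideal lattice. Their correspondences are generated by completely positive maps rather than by maps of spaces, and do not come with a Cartan subalgebra. The device of removing isotropy by twisting with an aperiodic transformation is due to J.~H.~Brown, L.~O.~Clark, A.~Sierakowski and A.~Sims \cite{BCSS}.

\section{Preliminaries and notation}\label{sec:prelim}

Ideals are closed and two-sided, and $\Cpt$ denotes the compact operators. Throughout, $X$ is the primitive ideal space of a non-zero separable, nuclear \csa. This includes all non-empty finite $T_0$-spaces. We use that $X$ is second countable, locally compact and sober. Compact sets need not be Hausdorff.

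\subsection{Open subsets of $X$}
Let $\Op(X)$ be the lattice of open sets. Write $V\ll U$ if there is a compact set between $V$ and $U$. Each $U$ is the directed union of the open sets $V\ll U$. If $V\ll U$, then $V\ll V'\ll U$ for some $V'$. Consequently, if $V\ll U_1\cup\dots\cup U_k$, then $V\ll V_1\cup\dots\cup V_k$ for some $V_i\ll U_i$.

By a \emph{finite lattice} we mean a finite sublattice $\Lat\subset\Op(X)$ containing $\emptyset$ and $X$. Let $\Lat(x)$ be its smallest member containing $x$. An \emph{exhaustion} is an increasing sequence of finite lattices $\Lat_n$ whose union is a basis. We write $X_n=\{\Lat_n(x)\mid x\in X\}$. This is a finite $T_0$-quotient of $X$ with $\Op(X_n)\cong\Lat_n$, and its points are themselves open subsets of $X$. If $U\in X_n$ is contained in a union of members of $\Lat_n$, then it is contained in one of them.

\begin{lemma}\label{points}
Let $(\Lat_n)$ be an exhaustion and $\Nb$ a filter in $\Op(X)$. Assume for each $U\in\Nb$ that $V\ll U$ for some $V\in\Nb$, and that $U$ contains a member of $\Nb\cap X_n$ for infinitely many $n$. Then $\Nb$ is the set of open neighbourhoods of a unique point of $X$.
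\end{lemma}
\begin{proof}
Clearly $\emptyset\notin\Nb$. Let $\bigcup_iU_i\in\Nb$. Some $V\in\Nb$ is covered by finitely many sets $O_j\in\bigcup_n\Lat_n$, each contained in some $U_i$. Take $W\in\Nb\cap X_n$ with $W\subset V$ and with $n$ so large that all $O_j$ lie in $\Lat_n$. Then $W\subset O_j$ for some $j$, so some $U_i$ lies in $\Nb$. Thus $\Nb$ is completely prime, and the claim follows since $X$ is sober.
\end{proof}

\subsection{$\E(X)$-theory and classification}
A \csa\ over $X$ is a \csa\ $A$ with a continuous map $\Prim(A)\to X$. The ideal corresponding to $U\in\Op(X)$ is written $A(U)$. We call $A$ \emph{tight} if $U\mapsto A(U)$ is a bijection onto the set of ideals. A finite $T_0$-space $Y$ is ordered by $x\leq y$ when $x\in\overline{\{y\}}$. The smallest neighbourhood of $y$ is $U_y=\{x\mid x\geq y\}$, and $i_yB$ denotes the \csa\ $B$ placed over the point $y$.

Let $\ee(X)$ be the category of separable \csa s over $X$ with morphism groups $\E(X;A,B)$. These are defined by asymptotic morphisms that asymptotically map each $A(U)$ into $B(U)$. We need the following results from \cite[Sections~2--4]{DM}.
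\begin{itemize}
\item[(E1)] $\ee(X)$ is the target of the universal half-exact, stable homotopy functor. It is triangulated, and $C^*$-direct sums are countable coproducts. A continuous map $\rho\colon X\to X'$ induces an exact functor $\rho_*\colon\ee(X)\to\ee(X')$.
\item[(E2)] For any exhaustion, $\E(X;A,B)\to\varprojlim_n\E(X_n;A,B)$ is surjective.
\item[(E3)] A class in $\E(X;A,B)$ is invertible if its image in $\E(A(U),B(U))$ is invertible for every $U\in\Op(X)$.
\item[(E4)] For $Y$ finite, $\E_*(Y;i_y\C,B)\cong\K_*(B(U_y))$ naturally.
\end{itemize}
By the usual mapping telescope argument, (E1) yields a Milnor $\varprojlim^1$-sequence for inductive limits in the first variable, compatible with the functors $\rho_*$.

A separable, nuclear, stable \csa\ is $\Oinf$-stable if and only if it is strongly purely infinite \cite{KR}. We use Kirchberg's classification in the following form, which is due to J.~Gabe \cite{Gabe22}.

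\begin{theorem}\label{classification}
Separable, nuclear, stable, strongly purely infinite, tight \csa s over $X$ that are $\E(X)$-equivalent are isomorphic over $X$.
\end{theorem}

Let $Y$ be finite. An object of $\ee(Y)$ is \emph{finite} if it lies in the triangulated subcategory generated by the $i_y\C$. For such an object $F$, the groups $\K_*(F(U))$ are finitely generated. A directed system $(B_j)$ in $\ee(Y)$, with compatible morphisms to $B$, \emph{approximates} $B$ if $\varinjlim\K_*(B_j(U))\to\K_*(B(U))$ is bijective for all $U\in\Op(Y)$. The functors $\rho_*$ preserve this property.

\begin{lemma}\label{approx}
Every object of $\ee(Y)$ is approximated by a sequence of finite objects. If $(B_j)$ approximates $B$ and $F$ is finite, then $\varinjlim\E_*(Y;F,B_j)\cong\E_*(Y;F,B)$.
\end{lemma}
\begin{proof}
The second claim follows from (E4) and the Five Lemma. For the first, start from $F_0=0$ and suppose that $F_j\to B$ is given. By (E4), we can bring a class in $\K_*(B(U_y))$ into the image by adding a suspension of $i_y\C$ to $F_j$. We can kill a class in the kernel of $\K_*(F_j(U_y))\to\K_*(B(U_y))$ by passing to its cone. All groups involved are countable, so one sequence can perform all these tasks. This gives bijectivity for the sets $U_y$. The general case follows by induction on the size of $U$, using the Mayer--Vietoris sequence for $U=U_y\cup(U\setminus\{y\})$ with $y$ minimal in $U$.
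\end{proof}

\subsection{$C^*$-diagonals}
A \emph{normalizer} of a subalgebra $\Delta\subset A$ is an element $v\in A$ with $v\Delta v^*\cup v^*\Delta v\subset\Delta$. We call $\Delta$ a \emph{Cartan subalgebra} if it is maximal abelian, contains an approximate unit of $A$, is the range of a faithful conditional expectation, and its normalizers generate $A$. It is a \emph{$C^*$-diagonal} if, in addition, each character of $\Delta$ extends uniquely to a state of $A$. Separable diagonal pairs are exactly the pairs $C_0(\mathcal G^{(0)})\subset C^*_r(\mathcal G,\Sigma)$ with $\mathcal G$ a second countable, principal, Hausdorff, \'etale groupoid \cite{Kumjian86,Renault08}.

For continuous-trace algebras we refer to \cite{RW}. A \csa\ with Hausdorff spectrum has continuous trace if and only if it satisfies Fell's condition: near each point of the spectrum, some element is a field of rank-one projections.

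\section{A continuous-trace model}\label{sec:ct}

\subsection{Finite spaces}
Let $\mathcal U$ be the unitary group of $L^\infty[0,1]$ with the strong topology, and put $G=\mathcal U/\mathbb T$. This is an \emph{abelian} Polish group, and it acts continuously by conjugation on $\Cpt=\Cpt(L^2[0,1])$. The group $\mathcal U$ is contractible, as one sees by replacing $u$ with $1$ on a growing interval. It is a $\mathbb T$-invariant subspace of the unit sphere of $L^2[0,1]$. Hence the induced map from $G$ to the projective space of $L^2[0,1]$ is a weak equivalence, and $G$ is a $K(\Z,2)$.

The multiplication on a $K(\Z,2)$ is unique up to homotopy, so the stable homotopy ring $R=\pi^s_*(G_+)$ is isomorphic to $\pi_*^s(\C P^\infty_+)$. Let $\sigma\colon S^2\to G$ generate $\pi_2(G)$. Since $S^1\wedge S^2_+\simeq S^1\vee S^3$, restriction of $S^1\wedge\sigma_+$ to the second summand gives a map
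\begin{equation}\label{bott}
S^3\to S^1\wedge G_+ .
\end{equation}
Let $\beta\in R_2$ be its stable class. Snaith's theorem \cite{Snaith} gives
\begin{equation}\label{snaith}
R[\beta^{-1}]=\Z[\beta,\beta^{-1}].
\end{equation}

\begin{definition}
Let $Y$ be a finite $T_0$-space. A \emph{$Y$-complex} is a pointed $G$-space $K$ built from the base point by successively attaching finitely many cells $G\times D^n$, each of which carries a label in $Y$. We write $K_{\leq y}$ for the union of the base point and the cells with label $\leq y$, and we require that a cell with label $y$ be attached to $K_{\leq y}$. A \emph{map} of $Y$-complexes is a pointed $G$-map $f\colon K\to L$ with $f(K_{\leq y})\subset L_{\leq y}$ for all $y$.
\end{definition}

We work with compactly generated spaces. Via $K\mapsto(K_{\leq y})_y$, the $Y$-complexes are the finite cell complexes for the projective model structure on $Y$-diagrams of pointed $G$-spaces. They are closed under cylinders, suspensions $\Sigma K$ and mapping cones. Their Spanier--Whitehead category $\mathfrak S(Y)$ has graded morphism groups
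\[
\{K,L\}_j=\varinjlim_n\,[\Sigma^{n+j}K,\Sigma^nL].
\]
It is triangulated by the mapping cone sequences, cf.~\cite{DellAmbrogio}, and it is generated by the complexes $S_y$, where $S_y$ is $G_+$ with label $y$.

Since $G$ is abelian, the action $G_+\wedge K\to K$ is a $G$-map, natural in $K$. So $R$ acts on $\mathfrak S(Y)$, and in particular there is a natural stable map $\beta\colon\Sigma^2K\to K$. If $K$ is a suspension, then \eqref{bott} shows that it is represented by an actual map.

Let $\Gamma(K)$ be the \csa\ of pointed $G$-maps $K\to\Cpt$. For $U\in\Op(Y)$, let $\Gamma(K)(U)$ consist of the maps that vanish on all cells with label outside $U$.

\begin{lemma}\label{gamma}
$\Gamma(K)$ is a separable continuous-trace \csa\ over $Y$, with spectrum $(K/G)\setminus\{*\}$ and with structure map given by the labels. Moreover, $\Gamma$ extends to an exact contravariant functor from $\mathfrak S(Y)$ to the finite objects of $\ee(Y)$.
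\end{lemma}
\begin{proof}
Attaching a cell replaces $\Gamma(K)$ by a pullback along the surjection $C(D^n,\Cpt)\to C(S^{n-1},\Cpt)$. By induction, $\Gamma(K)$ is separable and evaluation at any point other than $*$ maps it onto $\Cpt$. So $\Gamma(K)$ is a continuous field over the finite cell complex $K/G$, with fibre $0$ at $*$ and fibre $\Cpt$ elsewhere. Its elements are norm continuous functions. By functional calculus, a rank-one projection in one fibre therefore extends to a field of rank-one projections nearby. This is Fell's condition.

The functor $\Gamma$ takes maps, homotopies, suspensions and mapping cones to their $Y$-equivariant $C^*$-algebraic counterparts, and $\Gamma(S_y)=i_y\Cpt$. The second claim follows.
\end{proof}

\begin{proposition}\label{fullyfaithful}
The class $\Gamma(\beta)\in\E(Y;\Gamma(K),\Gamma(\Sigma^2K))$ is invertible, and $\Gamma$ induces isomorphisms
\[
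\{K,L\}_*[\beta^{-1}]\cong\E_*(Y;\Gamma(L),\Gamma(K)).
\]
\end{proposition}
\begin{proof}
By the Five Lemma, it suffices to prove the first claim for $K=S_y$. The map $\sigma$ induces the $*$-homomorphism $\Cpt\to C(S^2,\Cpt)$ that sends $a$ to $w\mapsto\sigma(w)a\sigma(w)^*$. It takes the projection onto the constant functions to the pullback of the tautological line bundle, which has degree $\pm1$. So $\Gamma(\beta)$ is the Bott class up to sign.

The comparison map is now defined. Localization is exact, so both sides take exact triangles in either variable to long exact sequences. We may therefore assume that $K=S_y$ and $L=S_x$. If $x\not\leq y$, both sides vanish. If $x\leq y$, the left side is $\Z[\beta,\beta^{-1}]$ by \eqref{snaith}, and the right side is $\K_*(\C)$ by (E4). Each power of $\beta$ is sent to an invertible class, hence to a generator.
\end{proof}

\begin{corollary}\label{realize}
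Let $K$ and $L$ be $Y$-complexes, with $K$ a suspension. For every $\kappa\in\E(Y;\Gamma(K),\Gamma(L))$ there are $k\geq1$ and a map $f\colon\Sigma^{2k}L\to K$ with $\Gamma(f)=\Gamma(\beta^k)\circ\kappa$. Every finite object of $\ee(Y)$ is isomorphic to $\Gamma(L')$ for some $Y$-complex $L'$.
\end{corollary}
\begin{proof}
For some $j\geq1$, the class $\Gamma(\beta^j)\circ\kappa$ comes from a stable map. Represent it by a map $\Sigma^{2l+2j}L\to\Sigma^{2l}K$, and compose with an actual map representing $\beta^l\colon\Sigma^{2l}K\to K$. This gives $f$. It follows that the objects isomorphic to some $\Gamma(L')$ are closed under cones. They are closed under suspension and include the $i_y\C$.
\end{proof}

For a continuous map $\rho\colon Y\to Y'$, relabelling turns a $Y$-complex $K$ into a $Y'$-complex $\rho_*K$, and $\Gamma(\rho_*K)=\rho_*\Gamma(K)$.

\subsection{A realization result}

\begin{theorem}\label{ctmodel}
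Let $A$ be a separable \csa\ over $X$. There are a separable continuous-trace \csa\ $C$ over $X$ and a class $\kappa\in\E(X;C,A)$ that induces isomorphisms $\K_*(C(U))\to\K_*(A(U))$ for all $U\in\Op(X)$.
\end{theorem}
\begin{proof}
We construct an exhaustion $(\Lat_n)$, $X_n$-complexes $K_n$ that are suspensions, pointed $G$-maps $f_n\colon K_{n+1}\to K_n$, and classes $\kappa_n\in\E(X_n;C_n,A)$, where $C_n=\Gamma(K_n)$. With $\phi_n=\Gamma(f_n)$, we require the following.
\begin{itemize}
\item[(a)] For each $U\in\Lat_n$ there is $V_U\in\Lat_{n+1}$ with $V_U\ll U$ and $\phi_n(C_n(U))\subset C_{n+1}(V_U)$.
\item[(b)] $\kappa_{n+1}\circ\phi_n=\kappa_n$ in $\ee(X_n)$.
\item[(c)] For each $U\in\Lat_n$, the kernel of $\K_*(C_n(U))\to\K_*(A(U))$ maps to zero in $\K_*(C_{n+1}(U))$.
\item[(d)] $\Lat_{n+1}$ contains a prescribed open set, and the image of $\kappa_{n+1}$ contains a prescribed element of $\K_*(A(U))$ for a prescribed $U\in\Lat_n$.
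\end{itemize}
The prescriptions in (d) are arranged to run through a basis of $X$ and through all elements of all groups $\K_*(A(U))$ with $U\in\bigcup_n\Lat_n$. Start with $\Lat_0=\{\emptyset,X\}$ and $K_0=*$.

\emph{The inductive step.}
Let $Y=\{0,1\}^{\Lat_n}$ with the product order. A \csa\ over $Y$ is a \csa\ with an arbitrary family of ideals indexed by $\Lat_n$. The indicator functions of the open sets give an embedding $\iota\colon X_n\to Y$. The functor $\iota_*$ is fully faithful, because it does not change the set of distinguished ideals.

For a family $v=(V_U)_{U\in\Lat_n}$ with $V_U\ll U$, let $A_v$ be $A$ with the ideals $A(V_U)$. The identity maps make $(A_v)$ a directed system over $Y$. It approximates $\iota_*A$, since finite unions and intersections commute with directed unions and $\K$-theory is continuous. By Lemma~\ref{approx}, $\iota_*\kappa_n$ lifts to some $\kappa'\in\E(Y;\iota_*C_n,A_v)$. The kernels in (c) are finitely generated, so after enlarging $v$ we may assume that $\kappa'$ kills them.

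Let $\Lat_{n+1}$ be generated by $\Lat_n$, the sets $V_U$ and the prescribed open set. The indicator functions of the $V_U$ define $\rho\colon X_{n+1}\to Y$ with $\rho_*A=A_v$. Approximate $A$ in $\ee(X_{n+1})$ by finite objects $F_j$. Then $(\rho_*F_j)$ approximates $A_v$. So for large $j$, the class $\kappa'$ lifts to a class $\kappa''\in\E(Y;\iota_*C_n,\rho_*F_j)$ that still kills the kernels, and the image of $F_j\to A$ contains the prescribed element.

By Corollary~\ref{realize} we may assume that $F_j=\Gamma(L)$, and $\Gamma(\beta^k)\circ\kappa''$ is induced by a map $f_n\colon\rho_*\Sigma^{2k}L\to\iota_*K_n$. Put $K_{n+1}=\Sigma^{2k}L$, and let $\kappa_{n+1}$ be $\Gamma(\beta^k)^{-1}$ followed by $F_j\to A$. Then (a), (c) and (d) hold, and $\rho_*\kappa_{n+1}\circ\phi_n=\kappa'$. Let $r\colon X_{n+1}\to X_n$ be the quotient map. As $V_U\subset U$, the identity maps form a natural transformation $\rho_*\to\iota_*r_*$. Applying it gives $\iota_*(r_*\kappa_{n+1}\circ\phi_n)=\iota_*\kappa_n$, which implies (b).

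\emph{The limit algebra.}
Let $C=\varinjlim(C_n,\phi_n)$ and $Z=(\varprojlim K_n/G)\setminus\{*\}$. The map $\phi_n$ is an isomorphism on the fibre over each point that $f_n$ does not send to $*$. Hence $C$ is a continuous field over $Z$ with fibres $\Cpt$, and it inherits Fell's condition from the $C_n$. So $C$ has continuous trace and spectrum $Z$.

For $z=(z_n)\in Z$ and large $n$, let $U_n(z)\in X_n$ be the label of $z_n$. By (a), we have $U_{n+1}(z)\ll U_n(z)$. By Lemma~\ref{points}, these sets form a neighbourhood basis of a point $p(z)\in X$. The set
\[
p^{-1}(U)=\{z\mid U_n(z)\subset U\text{ for some }n\}
\]
is open, so $p$ makes $C$ a \csa\ over $X$. The same formula shows that $C(U)=\varinjlim_{n\geq m}C_n(U)$ for $U\in\Lat_m$.

\emph{The limit class.}
The groups $H_{m,n}=\E_1(X_{\min(m,n)};C_n,A)$ form an inverse system in both indices. The Milnor sequences
\[
\varprojlim\nolimits^1_nH_{m,n}\into\E(X_m;C,A)\onto\varprojlim\nolimits_n\E(X_m;C_n,A)
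\]
form a tower in $m$. By (b), the $\kappa_n$ define a compatible family on the right. It lifts to a compatible family in the middle provided that $\varprojlim^1_m\varprojlim^1_nH_{m,n}=0$. This group is the quotient of $\prod_{m,n}H_{m,n}$ by the images of $1-s$ and $1-s'$, where $s$ and $s'$ are the structure maps lowering $m$ and $n$, respectively. If $h$ is supported on $\{m<n\}$, then $\sum_{k\geq0}s^kh$ is a finite sum in each coordinate, so $h$ lies in the image of $1-s$. Likewise, elements supported on $\{m\geq n\}$ lie in the image of $1-s'$. So the group vanishes.

By (E2), the compatible family comes from a class $\kappa\in\E(X;C,A)$. By (c) and (d), $\kappa$ induces isomorphisms on $\K$-theory for $U\in\bigcup_n\Lat_n$. Every open set is an increasing union of such sets, so the same holds for all $U$.
\end{proof}

\section{Local maps over $X$}\label{sec:local}

The map $p\colon Z\to X$ found above carries the right $\K$-theory, but it is in general far from open or surjective. This section, which is purely topological, repairs that.

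\begin{proposition}\label{local}
Let $Z$ be a second countable, locally compact Hausdorff space and let $p\colon Z\to X$ be continuous. There are a second countable, locally compact Hausdorff space $P$, continuous maps $g\colon Z\to P$ and $\pi\colon P\to X$ with $\pi g=p$, and a countable set $\Phi$ of continuous maps from open subsets of $P$ to $P$, with the following properties.
\begin{itemize}
\item[(P1)] The map $\pi^{-1}\colon\Op(X)\to\Op(P)$ is injective.
\item[(P2)] $f^{-1}(\pi^{-1}(U))\subset\pi^{-1}(U)$ for all $f\in\Phi$ and $U\in\Op(X)$.
\item[(P3)] For every $v\in P$ and every neighbourhood $N$ of $v$, there is an open set $U\ni\pi(v)$ with $\pi^{-1}(U)\subset\bigcup_{f\in\Phi}f^{-1}(N)$.
\end{itemize}
\end{proposition}

We may assume that $X$ and $Z$ are compact. Indeed, add to $X$ a point whose only neighbourhood is the whole space, and extend $p$ to the one-point compactification of $Z$. A solution for these spaces restricts to a solution on $\pi^{-1}(X)$. Fix a metric on $Z$.

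The space $P$ will be a closed subset of a Hilbert cube. At each stage we attach open subsets of $X$ to finitely many points of a finite-dimensional cube. Each of these sets will be compactly contained in the union of its neighbours, which leads to (P3). The sets will increase along the maps in $\Phi$, which leads to (P2).

\subsection{The finite stages}
Put $\epsilon_n=100^{-n}$. We shall choose finite sets $I_0,I_1,\dots$ and put
\[
Q_n=\prod_{k<n}[0,1]^{I_k},\qquad Q=\prod_{k\geq0}[0,1]^{I_k},\qquad d(s,t)=\max_k\epsilon_k\|s_k-t_k\|_\infty .
\]
A \emph{substitution of level $k$} is a map $f$ that replaces some of the coordinates in $I_0,\dots,I_k$ by constants and keeps all other coordinates. It acts on $Q$ and on $Q_n$ for $n>k$, and it does not increase distances. Each of our substitutions comes with a distinguished index $i\in I_k$, its \emph{key}, and we write $\key_f(s)=s_k(i)$.

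At stage $n$ we have sets $I_k$ and finite sets $\Phi_k$ of substitutions of level $k$, for $k<n$. We also have a finite lattice $\Lat_n$, a function $\lambda_n\colon Q_n\to\Lat_n$ with value $\emptyset$ outside a finite set, and a continuous map $g_n\colon Z\to Q_n$. Put
\[
\alpha_n(y,r)=\bigcup\{\lambda_n(y')\mid d(y,y')\leq r\}\in\Lat_n,\qquad
\theta_{k,n}=9\sum_{k<j<n}\frac{\epsilon_j}{\epsilon_k}<\frac1{10}.
\]
We require:
\begin{itemize}
\item[(S1)] $\lambda_n(y)\ll\alpha_n(y,\epsilon_n)$ for all $y\in Q_n$;
\item[(S2)] $p(z)\in\alpha_n(g_n(z),\epsilon_n)$ for all $z\in Z$;
\item[(S3)] $\lambda_n(y)\subset\lambda_n(fy)$ whenever $f\in\Phi_k$, $k<n$ and $\key_f(y)>\theta_{k,n}$.
\end{itemize}
At stage $0$ the cube $Q_0$ is a point, and we take $\Lat_0=\{\emptyset,X\}$ and $\lambda_0=X$.

Each step also uses a \emph{target} $T_n\subset Q_n$. We arrange that $T_n=\emptyset$ for infinitely many $n$. We also arrange that, for every $k$ and every open ball $B\subset Q_k$ with rational centre and radius, $T_n$ is the preimage of $B$ for infinitely many $n\geq k$. We now pass from stage $n$ to stage $n+1$, writing $\epsilon=\epsilon_n$.

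\emph{New coordinates and substitutions.}
Let $J_n$ be the finite set of pairs $a=(y_a,U_a)\in T_n\times X_n$ with $U_a\subset\lambda_n(y_a)$, and put $I_n=X_n\sqcup J_n$. Points of $Q_{n+1}$ are written $(y,c)$ with $y\in Q_n$ and $c\in[0,1]^{I_n}$. Let $e_i$ be the unit vector at $i\in I_n$. The set $\Phi_n$ consists of the substitutions
\[
f_a(y,c)=(y_a,e_a)\ \text{ with key }U_a,\qquad h_a(y,c)=(y_a,c)\ \text{ with key }a\qquad(a\in J_n).
\]

Let $U(c)$ be the intersection of the sets $U\in X_n$ with $c(U)>0$, with $U(c)=X$ if there are none. Call a triple $(y,c,W)$, where $W\in\Op(X)$, \emph{$r$-admissible} if
\[
\|c\|_\infty=1,\qquad W\ll U(c)\cap\alpha_n(y,r),
\]
and $U\subset\alpha_n(y,r)$ for all $U\in X_n$ with $c(U)>0$. The function $\lambda_{n+1}$ will be read off from finitely many $3\epsilon$-admissible triples.

\emph{Seeds.}
For $U\in X_n$ choose $U^-\ll U$ so large that
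\begin{equation}\label{shrink}
O'\ll\bigcup\{U^-\mid U\in X_n,\ U\subset O\}\qquad\text{whenever }O',O\in\Lat_n\text{ and }O'\ll O.
\end{equation}
There are three kinds of \emph{seeds}, all of them $2\epsilon$-admissible.

(i) The \emph{anchors} are the triples $(y,e_U,U^-)$ with $U\in X_n$ and $U\subset\lambda_n(y)$. By (S1), we have $\alpha_n(y,r)\ll\alpha_n(y,r+\epsilon)$. So \eqref{shrink} gives, for all $y\in Q_n$ and $r\geq0$,
\begin{equation}\label{anchors}
\alpha_n(y,r)\ll\bigcup\{U^-\mid(y',e_U,U^-)\text{ is an anchor and }d(y,y')\leq r+\epsilon\}.
\end{equation}

(ii) The triples $(y_a,e_a,U_a)$, $a\in J_n$, are seeds. They are admissible by (S1).

(iii) Cover $Z$ by finitely many open sets $Z_j$ with points $z_j\in Z_j$, such that $Z_j$ and $g_n(Z_j)$ have diameter at most $\epsilon$ and $p(Z_j)\subset U_j:=\Lat_n(p(z_j))$. Choose continuous functions $\chi_j\colon Z\to[0,1]$ supported in $Z_j$ with $\max_j\chi_j=1$. Put
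\[
c_n(z)=\max_j\chi_j(z)e_{U_j},\qquad g_{n+1}(z)=(g_n(z),c_n(z)),
\]
where the maximum is taken coordinatewise. By (S2), $U_j\subset\alpha_n(g_n(z),2\epsilon)$ for $z\in Z_j$. Also $p(z)\in U(c_n(z))$. So for each $z$ there is a $2\epsilon$-admissible triple $(g_n(z),c_n(z),W_z)$ with $p(z)\in W_z$. By compactness we can select finitely many of them so that every $z'\in Z$ satisfies $p(z')\in W_z$ and $d(g_{n+1}(z),g_{n+1}(z'))\leq\epsilon_{n+1}$ for a selected $z$. These are the remaining seeds.

\emph{Clusters.}
Say that a triple $(y,c,W)$ is \emph{covered} by a set $\mathcal C$ of triples if
\[
W\ll\bigcup\{W'\mid(y',c',W')\in\mathcal C,\ d((y,c),(y',c'))\leq\epsilon_{n+1}\}.
\]
A \emph{cluster} is a finite set $\mathcal C$ of $3\epsilon$-admissible triples whose first components lie within $6\epsilon$ of each other, such that each member is an anchor or is covered by $\mathcal C$.

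We attach to each seed $(y,c,W)$ a cluster that contains and covers it. By \eqref{anchors}, $W\ll\bigcup_b(U(c)\cap U_b^-)$, where $b=(y_b,e_{U_b},U_b^-)$ runs through the anchors with $d(y,y_b)\leq3\epsilon$. Choose $W_b\ll U(c)\cap U_b^-$ with $W\ll\bigcup_bW_b$. For each $b$, consider the polygonal path with corners
\[
(y,c),\qquad(y,\max(c,e_{U_b})),\qquad(y,e_{U_b}),\qquad(y_b,e_{U_b}).
\]
Choose points $(y^0,c^0),\dots,(y^l,c^l)$ along it, from its beginning to its end, with consecutive distances at most $\epsilon_{n+1}$. Choose open sets
\[
W_b=W^0\ll W^1\ll\dots\ll W^l\ll U(c)\cap U_b^-.
\]
Each triple $(y^j,c^j,W^j)$ is $3\epsilon$-admissible. Indeed, $U_b\subset\alpha_n(y^j,3\epsilon)$, the vector $c^j$ has norm one and vanishes wherever $c$ and $e_{U_b}$ both do, and $c^j=e_{U_b}$ whenever $y^j\neq y$. Each of these triples is covered by the next one, and the last one is covered by $b$. The seed, the anchors $b$ and all these triples form the desired cluster.

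Now let $f\in\Phi_k$ with $k<n$, and let $\mathcal C$ be a cluster with a member $(y,c,W)$ such that $\key_f(y)>\theta_{k,n+1}$. All points within $9\epsilon$ of $y$ satisfy $\key_f>\theta_{k,n}$. So (S3) gives $\lambda_n(y')\subset\lambda_n(fy')$ and $\alpha_n(y',3\epsilon)\subset\alpha_n(fy',3\epsilon)$ for all $(y',c',W')\in\mathcal C$. Thus $f$ takes the members of $\mathcal C$ to $3\epsilon$-admissible triples, and its anchors to anchors. Hence
\[
f\mathcal C=\{(fy',c',W')\mid(y',c',W')\in\mathcal C\}
\]
is a cluster. Start from the clusters attached to the seeds, and close up under these operations. Only finitely many triples arise, because each coordinate takes only finitely many values. Let $\mathcal A_n$ be the set of all of them, and put
\[
\lambda_{n+1}(y,c)=\bigcup\{W\mid(y,c,W)\in\mathcal A_n\}.
\]
Let $\Lat_{n+1}$ be generated by $\Lat_n$, the values of $\lambda_{n+1}$ and the $n$th member of a fixed countable basis of $X$.

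\emph{Verification.}
Every member of $\mathcal A_n$ is covered by $\mathcal A_n$; for anchors this holds because they are seeds. This gives (S1). The seeds (iii) give (S2). For levels $k<n$, (S3) holds by construction.

For level $n$, let $(y,c,W)\in\mathcal A_n$ and $a\in J_n$. If $c(U_a)>0$, then $W\subset U_a\subset\lambda_{n+1}(y_a,e_a)$, which is (S3) for $f_a$. Suppose that $c(a)>0$. In the clusters attached to the seeds, the coordinate $a$ is non-zero only on the first two legs of the paths starting at $(y_a,e_a)$, where the first component is $y_a$. The operations $\mathcal C\mapsto f\mathcal C$ change neither $c$ nor $W$. So $(y_a,c,W)\in\mathcal A_n$, which is (S3) for $h_a$. This completes the induction.

\subsection{The limit}
\begin{proof}[Proof of Proposition~\ref{local}]
For $s\in Q$, define $\alpha_n(s,r)$ by projecting $s$ to $Q_n$. By \eqref{anchors} and by admissibility,
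\[
\alpha_n(s,r)\ll\alpha_{n+1}(s,r+\epsilon_n),\qquad\alpha_{n+1}(s,r)\subset\alpha_n(s,r+3\epsilon_n).
\]
Hence, for $m>n$,
\begin{equation}\label{compare}
\alpha_n(s,r)\ll\alpha_m(s,r+2\epsilon_n),\qquad\alpha_m(s,r)\subset\alpha_n(s,r+4\epsilon_n).
\end{equation}
Let $P$ be the set of $s\in Q$ such that, for each $r>0$, $\alpha_m(s,r)\neq\emptyset$ for all large $m$. It is closed in $Q$. For $s\in P$ consider the filter
\[
\Nb(s)=\{U\in\Op(X)\mid\text{there is }r>0\text{ with }\alpha_m(s,r)\subset U\text{ for all large }m\}.
\]
We record three facts about $s\in P$.
\begin{itemize}
\item[(A)] For each $r>0$ there is $O\in\Nb(s)$ with $O\ll\alpha_m(s,r)$ for all large $m$.
\item[(B)] If $U\in X_n$ and $s_n(U)>1/2$, then $U\in\Nb(s)$.
\item[(C)] For each $n$ there is $i\in I_n$ with $s_n(i)>1/2$ such that either $i\in J_n$, or $i=U\in X_n$ and $U\subset\alpha_n(s,4\epsilon_n)$.
\end{itemize}
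For (A), take $O=\alpha_n(s,r/2)$ with $16\epsilon_n\leq r$ and use \eqref{compare}. For the other two, note that $\alpha_m(s,\epsilon_{n+1})\subset\alpha_{n+1}(s,5\epsilon_{n+1})$ for $m>n$. The triples $(y,c,W)\in\mathcal A_n$ that contribute to the right side satisfy $\|c-s_n\|_\infty\leq1/20$. In (B), they all have $c(U)>0$ and hence $W\subset U$. For (C), there is at least one such triple since $s\in P$, and we take $i$ with $c(i)=1$.

Apply (B) and (C) at the stages with $T_n=\emptyset$. Together with (A), they show that Lemma~\ref{points} applies to $\Nb(s)$. Let $\pi(s)$ be the corresponding point of $X$. The condition $U\in\Nb(s)$ is open in $s$, so $\pi$ is continuous.

The maps $g_n$ define a continuous map $g\colon Z\to Q$. By (S2), $g(z)\in P$ and every member of $\Nb(g(z))$ contains $p(z)$. Conversely, let $p(z)\in O\in\bigcup_n\Lat_n$. At stage $n$, choose $j$ with $\chi_j(z)=1$. If $n$ is large, then $p(z_j)\in O\in\Lat_n$, so $U_j\subset O$. By (B), $O\in\Nb(g(z))$. Thus $\pi g=p$.

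Let $\Phi=\bigcup_k\Phi_k$, with $\dom f=\{s\in P\mid\key_f(s)>1/2\}$. For $s\in\dom f$ and small $r$, (S3) gives $\alpha_m(s,r)\subset\alpha_m(fs,r)$ for all large $m$. So $fs\in P$ and $\Nb(fs)\subset\Nb(s)$. This proves (P2).

For (P3), choose an open rational ball $B\subset Q_k$ whose preimage in $P$ contains $v$ and lies in $N$. Choose $r>0$ so that $B$ contains the closed $r$-ball about the image of $v$. By (A), there is an open set $O\ni\pi(v)$ with $O\subset\alpha_n(v,r)$ for large $n$. Let $s\in\pi^{-1}(O)$. Choose $n$ such that $T_n$ is the preimage of $B$ and $\alpha_n(s,4\epsilon_n)\subset O\subset\alpha_n(v,r)$. Take $i$ as in (C). If $i=a\in J_n$, then $s\in\dom h_a$ and $h_a(s)\in N$. If $i=U\in X_n$, then $U\subset\alpha_n(v,r)$, so $U\subset\lambda_n(y)$ for some $y\in T_n$. Then $a=(y,U)$ lies in $J_n$, $s\in\dom f_a$ and $f_a(s)\in N$.

For (P1), let $O_1,O_2$ be open and $x\in O_1\setminus O_2$. Choose $n$ and $O',O\in\Lat_n$ with $x\in O'\ll O\subset O_1$. By \eqref{shrink}, there is $U\in X_n$ with $x\in U^-$ and $U\subset O_1$. By \eqref{compare}, the values of $\lambda_n$ cover $X$, so $(y,e_U,U^-)$ is an anchor for some $y$. Put $y^{n+1}=(y,e_U)$. Using \eqref{anchors} with $r=0$, choose recursively points $y^m\in Q_m$ with $x\in\lambda_m(y^m)$ and $d(y^m,y^{m+1})\leq\epsilon_m$, where we extend by zeros to $Q$. Their limit $s$ satisfies $x\in\alpha_m(s,2\epsilon_m)$ for all $m>n$. So $s\in P$ and every neighbourhood of $\pi(s)$ contains $x$, whence $\pi(s)\notin O_2$. Also $s_n(U)>1/2$, so $\pi(s)\in U\subset O_1$ by (B).
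\end{proof}

\section{A Cuntz--Pimsner model}\label{sec:pimsner}

\begin{theorem}\label{tightmodel}
Let $C$ be a separable continuous-trace \csa\ over $X$. Then $C$ is $\E(X)$-equivalent to a separable, nuclear, stable, strongly purely infinite, tight \csa\ $\Toe$ over $X$ that has a $C^*$-diagonal. Moreover, $\Toe$ satisfies condition (3) of Theorem~\ref{thm1}.
\end{theorem}

We construct $\Toe$ first. The theorem will follow from Lemmas~\ref{ideals}, \ref{infinite} and~\ref{diagonal}.

\subsection{The correspondence}
After adding a contractible summand $i_xC_0[0,1)$, we may assume that $C\neq0$. Let $Z$ be the spectrum of $\Sus C$, and apply Proposition~\ref{local} to its structure map. Put
\[
\Omega=\bigl(Z\times P\times[0,1)\bigr)\setminus\{(z,g(z),0)\mid z\in Z\},\qquad\varpi(z,s,t)=\pi(s).
\]
Let $D$ be the ideal of $\Sus C\otimes C_0(P\times[0,1))$ with spectrum $\Omega$. Since $\pi g=p$, we have an extension
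\[
D\into\Sus C\otimes C_0(P\times[0,1))\onto\Sus C
\]
over $X$. Its middle term is equivariantly contractible, so $D\cong\Sus^2C\cong C$ in $\ee(X)$. We write $D(V)$ for the ideal given by an open set $V\subset\Omega$, and $D(U)=D(\varpi^{-1}(U))$ for $U\in\Op(X)$.

Choose positive elements $a_l\in D$ of rank at most one in each fibre that generate $D$ as an ideal, and list each of them infinitely often. Replace $D$ by the Morita equivalent algebra of compact operators on $\bigoplus_l\overline{a_lD}$. Now $D$ is stable, and hence locally isomorphic to the trivial field with fibre $\Cpt$. It has orthogonal multiplier projections $q_l$, of rank at most one in each fibre, with $\sum_lq_l=1$ strictly.

Let $(z_k)$ be dense in $Z$. Let $(\tau_i)$ be dense in $(-1,1)$ and linearly independent over $\mathbb Q$. Consider the maps
\[
(z,s,t)\mapsto(z_k,f(s),t+\tau_i),\qquad f\in\Phi,
\]
each defined on the open subset of $\Omega$ where $s\in\dom f$ and $0<t+\tau_i<1$. Cover the domain of each by countably many open sets $N$ such that $D$ is trivial over $N$ and over an open set containing the image of $N$, and fix trivializations. List the restricted maps, with their trivializations, as $F_j\colon N_j\to\Omega$, each of them infinitely often. Properties (P1)--(P3) pass to $\Omega$, $\varpi$ and $(F_j)$, by the density of $(z_k)$ and $(\tau_i)$.

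For $V\subset\Omega$ open, put $\widehat V=\bigcup_jF_j^{-1}(V)$. Then
\begin{equation}\label{hull}
V\subset\widehat V=\varpi^{-1}(U)\qquad\text{for some }U\in\Op(X).
\end{equation}
Indeed, let $U$ be the union of the sets that (P3) provides for the points of $V$ and the neighbourhood $V$. Then $V\subset\varpi^{-1}(U)\subset\widehat V$, and (P2) gives $\widehat V\subset\varpi^{-1}(U)$.

Let $\Ec_j=D(N_j)$ as a right Hilbert $D$-module. Using the trivializations, define a non-degenerate left action by $(a\xi)(w)=a(F_j(w))\xi(w)$. Put $\Ec=\bigoplus_j\Ec_j$. The inner products $\langle\Ec,D(V)\Ec\rangle$ span a dense subspace of $D(\widehat V)$.

For a word $\mu=j_1\cdots j_k$, put $\Ec_\mu=\Ec_{j_1}\otimes_D\dots\otimes_D\Ec_{j_k}$ and $F_\mu=F_{j_1}\circ\dots\circ F_{j_k}$, with $\Ec_\emptyset=D$. Then $\Ec_\mu\cong D(\dom F_\mu)$. At a point $w$, the left action is evaluation at $F_\mu(w)$ followed by an isomorphism of fibres. If $\mu\neq\emptyset$, then $F_\mu$ translates the last coordinate by a \emph{non-zero} constant $\tau_\mu$.

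Let $\Toe$ be the Toeplitz algebra of $\Ec$, acting on the Fock module $\Fock=\bigoplus_\mu\Ec_\mu$, cf.~\cite{Pimsner}. It is the closed span of the monomials $T_\xi T_\eta^*$ with $\xi\in\Ec_\mu$ and $\eta\in\Ec_\nu$, where $T_\xi\zeta=\xi\otimes\zeta$. The left action on $\Ec$ is injective by \eqref{hull} and has infinite multiplicity, so no non-zero element of $D$ acts compactly. Hence $\Toe$ is also the Cuntz--Pimsner algebra of $\Ec$. It is separable, and it is nuclear by \cite[Theorem~7.2]{Katsura04}. It is stable because it contains $D$ non-degenerately.

\subsection{Ideals and pure infiniteness}
Compression to $\Ec_\emptyset$ gives a conditional expectation $\Psi\colon\Toe\to D$ with $\Psi(T_\xi^*bT_\xi)=\langle\xi,b\xi\rangle$. For $\zeta\in\Ec_j$, let $\zeta^{(n)}$ denote copies of $\zeta$ in summands of $\Ec$ that repeat $\Ec_j$ and whose indices tend to infinity. For all $b\in\Toe$,
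\begin{equation}\label{fresh}
T_{\zeta^{(n)}}^*bT_{\zeta^{(n)}}\to\langle\zeta,\Psi(b)\zeta\rangle,\qquad T_{\zeta_1^{(n)}}^*bT_{\zeta_2^{(n)}}\to0,
\end{equation}
where in the second limit $\zeta_1^{(n)}$ and $\zeta_2^{(n)}$ are taken in different summands. It suffices to check this on monomials. It is clear for $b\in D$. For any other monomial both expressions vanish for large $n$, as its words involve only finitely many letters.

Let $\Toe(U)$ be the ideal of $\Toe$ generated by $D(U)$.

\begin{lemma}\label{ideals}
The ideals $\Toe(U)$ make $\Toe$ tight over $X$, we have $\Toe(U)\cap D=D(U)$, and $D\into\Toe$ is an $\E(X)$-equivalence. A positive element $b\in\Toe$ generates the same ideal as the elements
\begin{equation}\label{generators}
\langle\zeta,\langle\xi,b\xi\rangle\zeta\rangle,\qquad\xi\in\Ec_\mu,\ \zeta\in\Ec_j,
\end{equation}
where $\mu$ and $j$ are arbitrary.
\end{lemma}
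\begin{proof}
By (P2), $D(U)\Ec\subset\Ec D(U)$. So $\Ec/\Ec D(U)$ is a correspondence over $D/D(U)$, with Fock module $\Fock/\Fock D(U)$. The quotient $\Toe/\Toe(U)$ is generated by a representation of this correspondence, and it maps onto its Toeplitz algebra. By the universal property of the latter, this map is an isomorphism. Thus $\Toe(U)$ is the kernel of the action of $\Toe$ on $\Fock/\Fock D(U)$. In particular, $\Toe(U)\cap D=D(U)$. By (P1), the map $U\mapsto\Toe(U)$ is an order embedding.

Let $b\geq0$, and let $D(V)$ be the ideal of $D$ generated by the elements $\langle\xi,b\xi\rangle$. The elements \eqref{generators} generate $D(\widehat V)$, which is of the form $D(U)$ by \eqref{hull}. By \eqref{fresh}, applied to $T_\xi^*bT_\xi$, they lie in the ideal generated by $b$. Conversely, $V\subset\widehat V$ shows that $b$ acts as zero on $\Fock/\Fock D(U)$. So $b$ generates $\Toe(U)$. As $\Toe$ is separable, every ideal is generated by one positive element. Hence $\Toe$ is tight.

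By \eqref{hull}, each correspondence $\Ec/\Ec D(U)$ is full and has injective left action. By \cite[Theorem~4.4]{Pimsner}, the inclusions $D\to\Toe$ and $D/D(U)\to\Toe/\Toe(U)$ are $\KK$-equivalences. All algebras involved are nuclear, so the Five Lemma shows that $D(U)\to\Toe(U)$ is one as well. Now apply (E3).
\end{proof}

\begin{lemma}\label{infinite}
$\Toe$ is strongly purely infinite.
\end{lemma}
\begin{proof}
Let $a,b\in\Toe$ be positive, let $x\in\Toe$ and let $\delta>0$. By \cite[Definition~5.1]{KR}, it suffices to find $s,t\in\Toe$ such that $s^*as-a$, $t^*bt-b$ and $t^*xs$ have norm less than $\delta$. By Lemma~\ref{ideals}, there is a finite sum with $r_k\in\Toe$ and
\[
\Bigl\|a-\sum_kr_k^*\langle\zeta_k,\langle\xi_k,a\xi_k\rangle\zeta_k\rangle r_k\Bigr\|<\delta .
\]
Put $s_n=\sum_kT_{\xi_k}T_{\zeta_k^{(n)}}r_k$, and define $t_n$ from $b$ in the same way. Choose all copies that occur in $s_n$ and $t_n$ in pairwise different summands. By \eqref{fresh}, $s_n$ and $t_n$ are as required for large $n$.
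\end{proof}

\subsection{The diagonal}
The Fock module is the direct sum of the \emph{blocks} $\Fock_{l,\mu}=q_l\Ec_\mu$. Let $e_{l,\mu}$ be the projection onto $\Fock_{l,\mu}$, and let $\Delta$ consist of the elements of $\Toe$ that commute with all $e_{l,\mu}$.

\begin{lemma}\label{diagonal}
$\Delta$ is a $C^*$-diagonal in $\Toe$.
\end{lemma}
\begin{proof}
The projection $q_l$ acts on $\Ec_\mu\cong D(\dom F_\mu)$ with rank at most one in each fibre. So the compact operators on $\Fock_{l,\mu}$ form a commutative algebra, and hence so do the adjointable ones. Thus $\Delta$ is commutative. It contains $\bigoplus_lq_lDq_l$, and therefore an approximate unit of $\Toe$.

The monomials $v=T_\xi T_\eta^*$ with $\xi\in\Fock_{l,\mu}$ and $\eta\in\Fock_{k,\nu}$ span a dense subspace of $\Toe$. Such a monomial maps $\Fock_{k,\nu\omega}$ into $\Fock_{l,\mu\omega}$ for each word $\omega$, and it kills all other blocks. So $v$ is a normalizer, and $v^*v$ and $vv^*$ lie in $\Delta$. The faithful map $\Theta(b)=\sum_{l,\mu}e_{l,\mu}be_{l,\mu}$ fixes $v$ if $(l,\mu)=(k,\nu)$ and kills it otherwise. Hence $\Theta$ is a faithful conditional expectation from $\Toe$ onto $\Delta$.

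The monomials with $\xi,\eta\in\Fock_{l,\mu}$ generate a subalgebra of $\Delta$ whose approximate units converge strongly to $p_{l,\mu}=\sum_\omega e_{l,\mu\omega}$. An element that commutes with $\Delta$ therefore commutes with $e_{l,\mu}=p_{l,\mu}-\sum_jp_{l,\mu j}$. So $\Delta$ is maximal abelian, and it is a Cartan subalgebra.

Let $\psi$ be a state of $\Toe$ that restricts to a character of $\Delta$. It remains to show that $\psi=\psi\circ\Theta$, that is, that $\psi(v)=0$ when $(l,\mu)\neq(k,\nu)$. If $v^2=0$, then $v^*v$ and $vv^*$ are orthogonal elements of $\Delta$. So $\psi$ vanishes on one of them, and $\psi(v)=0$ by the Cauchy--Schwarz inequality. This applies if $\mu=\nu$, and if neither word extends the other, since then $T_\eta^*T_\xi=0$.

After taking adjoints, we are left with the case $\mu=\nu\omega$ and $\omega\neq\emptyset$. Then $T_\eta^*T_\xi=T_\zeta$ for some $\zeta\in\Ec_\omega$. Choose finitely many non-negative continuous functions $h_i$ of the last coordinate of $\Omega$, with $\sum_ih_i^2=1$ and with supports of length less than $|\tau_\omega|$. They are central multipliers of $D$, and $h_i\Ec_\omega h_i=0$. So $v$ is the sum of the monomials $T_{\xi h_i}T_{\eta h_i}^*$, each of which has square zero. Hence $\psi(v)=0$.
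\end{proof}

This completes the proof of Theorem~\ref{tightmodel}.

\subsection{A characterization result}
\begin{proof}[Proof of Theorem~\ref{thm1}]
We may assume that $A\neq0$. Suppose that (1) holds, and take $C$ and $\kappa$ from Theorem~\ref{ctmodel}. For each $U$, the algebras $C(U)$ and $A(U)$ are nuclear and satisfy the UCT. So $\kappa$ is invertible in $\E(C(U),A(U))$, and (E3) gives (2).

If (2) holds, then $A$ is isomorphic to the algebra $\Toe$ of Theorem~\ref{tightmodel}, by Theorem~\ref{classification}. This gives (3) and (4). Condition (3) implies (1), since type~I algebras satisfy the UCT.

Suppose finally that $A=C^*_r(\mathcal G,\Sigma)$ as in (4). Since $A$ is nuclear, $\mathcal G$ is amenable \cite{Takeishi}. For an amenable principal groupoid, every ideal is the \csa\ of the restriction of $(\mathcal G,\Sigma)$ to an open invariant set \cite{Renault91}. So every ideal of $A$ is separable and nuclear and has a Cartan subalgebra. By \cite{BL}, it satisfies the UCT.
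\end{proof}

\begin{corollary}
Let $A$ be a separable, nuclear \csa.
\begin{itemize}
\item[(1)] $A\otimes\Oinf\otimes\Cpt$ has a $C^*$-diagonal if and only if all ideals of $A$ satisfy the UCT.
\item[(2)] $A\otimes\mathcal O_2\otimes\Cpt$ has a $C^*$-diagonal.
\item[(3)] If $A$ is purely infinite and has finitely many ideals, then $A\otimes\Cpt$ has a $C^*$-diagonal if and only if the simple subquotients of $A$ satisfy the UCT.
\end{itemize}
\end{corollary}
\begin{proof}
The ideals of $A\otimes\mathcal O_n\otimes\Cpt$ are the algebras $I\otimes\mathcal O_n\otimes\Cpt$, where $I$ is an ideal of $A$. They are $\KK$-equivalent to $I$ if $n=\infty$, and to $0$ if $n=2$. In (3), $A\otimes\Cpt$ is $\Oinf$-stable by \cite{PR,KR}. By the two-out-of-three property of the UCT, its ideals satisfy the UCT if and only if its simple subquotients do.
\end{proof}

The condition in (3) says that $A$ lies in the bootstrap class $\mathcal B(\Prim(A))$ of \cite{MN09}.

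\section{A counterexample to untwisted models}\label{sec:op}

Continuous-trace algebras that are not isomorphic to their opposites are well known, cf.~\cite{Phillips}. We show that the sign of a Dixmier--Douady class is still visible in $\E$-theory over a finite quotient of the spectrum.

Triangulate the unit sphere $S^3$ by simplices of diameter less than $1$, and let $Y$ be the set of simplices, ordered by inclusion. A point $z\in S^3$ lies in the interior of a unique simplex $[y_0<\dots<y_n]$ of the barycentric subdivision. As in \cite{MN12}, put $m(z)=y_0$ and $M(z)=y_n$. The maps $M\colon S^3\to Y$ and $m\colon S^3\to Y^\op$ are continuous. For $k\in\Z=H^3(S^3;\Z)$, let $B_k$ be the stable continuous-trace algebra with spectrum $S^3$ and Dixmier--Douady class $k$. We regard it as a \csa\ over $Y$ via $M$. Recall that $B_k^\op\cong B_{-k}$ over $S^3$, and that $\K_1(B_k)=\Z/k$ for $k\geq1$ \cite{Rosenberg}.

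\begin{lemma}\label{sign}
$B_1$ and $B_{-1}$ are not $\E(Y)$-equivalent.
\end{lemma}
\begin{proof}
For a \csa\ $B$ over $Y$, regard $B\otimes B_k$ as a \csa\ over $Y\times Y^\op$, using $m$ in the second factor. Let $J_k(B)$ be its ideal for the open set $\{(y,y')\mid y\geq y'\}$. The functor $B\mapsto\K_*(J_k(B))$ is half-exact, stable and homotopy invariant, so it factors through $\ee(Y)$.

The spectrum of $J_k(B_l)$ is the open set $N=\{(z,w)\mid M(z)\geq m(w)\}$, which contains the diagonal. If $(z,w)\in N$, then $z$ and $w$ lie in simplices with a common vertex. So $N\subset N'=\{(z,w)\mid z\neq-w\}$. The two projections $N'\to S^3$ are homotopic. Hence the Dixmier--Douady class of $J_k(B_l)$ depends only on $k+l$, and so does the group $H_{k+l}=\K_*(J_k(B_l))$. If $B_1$ and $B_{-1}$ were equivalent, we would have $H_{k+1}\cong H_{k-1}$, and thus $H_{2k}\cong H_0$, for all $k$.

The group $H_0=\K^*(N)$ is finitely generated, because $N$ is a union of open cells in a finite cell complex. Identify $N'$ with $\R^3\times S^3$ over the second projection, so that the diagonal becomes $\{0\}\times S^3$. Then $N$ contains the product $N''$ of a small open ball with $S^3$. The inclusion $N''\subset N'$ induces an isomorphism on the $\K$-theory of the corresponding ideals of $B_0\otimes B_k$, and this isomorphism factors through $H_k$. So $\Z/k$ is a direct summand of $H_k$ for every $k\geq1$. A finitely generated group cannot contain $\Z/2k$ for all $k$.
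\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose distinct integers $n_y\geq1$ for $y\in Y$. Form a finite $T_0$-space $X$ from $Y$ by adding, for each $y$, $n_y$ new minimal points whose only immediate successor is $y$. Then $Y$ is open in $X$ and consists of the non-minimal points. Since the $n_y$ are distinct, every homeomorphism of $X$ fixes $Y$ pointwise.

Regard $B_1$ as a \csa\ over $X$, and let $A$ be the tight model from Theorem~\ref{tightmodel}. Its ideals satisfy the UCT. Over $Y$, the algebra $A(Y)$ is equivalent to $B_1$. Passing to opposite algebras is an automorphism of $\ee(Y)$, so $A(Y)^\op$ is equivalent to $B_{-1}$. An isomorphism $A\to A^\op$ would induce a homeomorphism of $X$. It would therefore restrict to an isomorphism $A(Y)\to A(Y)^\op$ over $Y$, contrary to Lemma~\ref{sign}.

Full and reduced groupoid \csa s are isomorphic to their opposites \cite{BS}, so $A$ is not one of them. If $A$ were $\E(X)$-equivalent to a commutative \csa\ over $X$, it would be $\E(X)$-equivalent to $A^\op$, and hence isomorphic to $A^\op$ by Theorem~\ref{classification}.
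\end{proof}

\begin{remark}
For a unital algebra $A$, Theorem~\ref{thm1} applies only to $A\otimes\Cpt$. To pass to $A$ one would like a full projection in the diagonal that represents $[1_A]$, and our construction does not provide one. The simple unital case is settled in \cite{ES2}. We do not know whether the unital analogue of Theorem~\ref{thm1} holds in general.
\end{remark}

\end{document}
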